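\documentclass{amsart}

\usepackage{geometry}
\usepackage[all]{xy}
\usepackage{amssymb}
\usepackage{amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{se}[thm]{}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[A Torelli theorem up to isogeny]{Mumford curves and a Torelli theorem up to isogeny\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
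\noindent We study the curves whose Jacobian is isogenous to a power of the Jacobian of a given curve $X$ of genus at least four. If $X$ is very general, in any characteristic, these are just the Frobenius twists of $X$. For the first power, we find curves $X$ with the same property over $\overline{\Q}$ and over $\overline{\F_p(t)}$. The proofs compare multiplicative periods of Mumford curves.
\end{abstract}

\maketitle

\section*{Introduction}

Torelli's theorem recovers a curve from its principally polarized Jacobian. We ask whether the curve can still be recovered if one only knows the isogeny class of the Jacobian, or of a power of it. For very general complex curves this is known to be so. Here we settle the question for very general curves in positive characteristic, and we show that curves determined by the isogeny class of their Jacobian already exist over global fields.

In detail, let $X$ be a curve of genus $g$ over an algebraically closed field, and let $D$ be a curve with an isogeny $JD\to (JX)^n$. If $X$ is a Mumford curve over a valued field $K$, then so is $D$, and the isogeny fits into a diagram
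$$\xymatrix{0\ar[r] & M\ar[r]\ar[d] & \Hom(M,K^*)\ar[r]\ar[d] & JD\ar[r]\ar[d] & 0\\
0\ar[r] & H^n\ar[r] & \Hom(H,K^*)^n\ar[r] & (JX)^n\ar[r] & 0}$$
where $H$ and $M$ are the first homology groups of the reduction graphs of $X$ and $D$. What can $D$ be? For $g\le 3$, Jacobians are dense in the moduli space of principally polarized abelian varieties, and there are many possibilities. In characteristic $p$ there are also, in every genus, the \emph{Frobenius twists} $X^{(m)}$ with $m\in p^{\Z}$. In characteristic zero we agree that $X$ is its only Frobenius twist.

Call $X$ \emph{very general} if its moduli point lies over the generic point of the moduli space $M_g$ over the prime field. We prove that if $X$ is very general of genus $g\ge 4$, then $n=1$ and $D$ is a Frobenius twist of $X$ (Theorem \ref{generic}). There is no restriction on the characteristic or on the degree of the isogeny, and the isogeny need not respect polarizations. Small fields carry no very general curves. Nevertheless, over any algebraically closed field other than $\overline{\F}_p$, we find a Zariski dense set of curves $X$ of genus $g\ge4$ such that every curve with Jacobian isogenous to $JX$ is a Frobenius twist of $X$ (Theorem \ref{global}).

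Over $\C$, the case $n=1$ of the first result is the theorem of Bardelli and Pirola \cite{BP}. It was extended to certain subvarieties of $M_g$ by Marcucci, Naranjo and Pirola (\cite{MNP}, \cite{NP}), and to all $n$ by de Gaay Fortman and Schreieder \cite{GS}, who also treat hyperelliptic curves. These proofs use Hodge theory and Gauss maps, and for $n>1$ a theorem of Lu and Zuo on Shimura curves in the Torelli locus. As far as we know, the question was open in positive characteristic and over $\overline{\Q}$, even for $n=1$. The related problem of finding an abelian variety isogenous to \emph{no} Jacobian was solved over $\overline{\Q}$ by Chai--Oort \cite{CO} and Tsimerman \cite{Ts} (see also \cite{MZ}), and over $\overline{\F_p(t)}$ by Shankar and Tsimerman \cite{ST}.

Our method is to make $X$ into a Mumford curve in many ways at once, with a fixed graph and arbitrary edge lengths. The valuations of the periods of $D$ then fill up a convex cone of quadratic forms, each of which comes from a metric graph. Such forms have been studied in connection with the tropical Torelli map (\cite{CV}, \cite{BMV}, \cite{MV}), and they are played off against degenerations with several parameters in \cite{EGS}. We show that a straight line can rarely pass from one graph to another (cf.\ \ref{segment}). This forces $M$ to be an orthogonal sum of rescaled copies of $H$ (cf.\ \ref{split}). The expression of the periods as infinite products of cross ratios then shows that the scaling factors are powers of $p$ (cf.\ \ref{scalar}). To reach global fields, we combine large Galois images with equidistribution of Hecke points, an idea of Pink \cite{Pink}. The large Galois images are obtained as in \cite{ST}.

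\section{Periods and graph forms}

We first collect the facts that we need about uniformization and about graphs. Curves are smooth, projective and connected unless they are called stable. The characteristic is denoted by $p$. In characteristic zero, ``a power of $p$'' means $1$, and statements about the prime $p$ are to be ignored. For every prime $\ell$, including $p$, we write $T_\ell A$ for the inverse limit of the groups of geometric $\ell^j$-torsion points of $A$. Graphs are finite and may have loops and multiple edges. A \emph{cycle} is an oriented simple closed path, viewed as a homology class.

\begin{se}[Uniformization]\label{unif}
Let $K$ be algebraically closed and complete for a non-trivial real valuation $v$. A principally polarized abelian variety $A$ over $K$ with toric reduction is a quotient $\Hom(H,K^*)/H$. Here $H$ is a lattice, embedded by a symmetric pairing $q_A\colon H\times H\to K^*$, and $Q_A:=v\circ q_A$ is positive definite. Homomorphisms lift to the tori (cf.\ \cite{BL}). There are natural surjections
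$$\pi_\ell\colon T_\ell A\to H\otimes\Z_\ell .$$
For $\ell\ne p$ the kernel is Lagrangian. The map $\pi_p$ is bijective, so $A$ is ordinary.

Suppose that $\End(A)=\Z$, that $B$ is principally polarized, and that $\varphi\colon B\to A^n$ is a quasi-isogeny. Put $W=\Q^n$. The polarization of $B$ is the pull-back of the tensor product of that of $A$ with a positive definite rational form $S$ on $W$. Set $L_\ell:=\varphi(T_\ell B)\subset T_\ell A\otimes W$. The variety $B$ has toric reduction, $\varphi$ identifies its lattice with a lattice $M\subset H\otimes W$, and
\begin{equation}\label{transfer}
M\otimes\Z_\ell=(\pi_\ell\otimes1)(L_\ell),\qquad q_B=q_A\otimes S,\qquad Q_B=Q_A\otimes S .
\end{equation}
The second equality holds in $K^*\otimes\Q$, that is, up to roots of unity.
\end{se}

\begin{df}
Let $M$ be a lattice, identified with $H_1(G,\Z)$ for a connected graph $G$. The coefficient of an edge $e$ is a linear form $y_e$ on $M$, defined up to sign. The set $Y$ of non-zero $y_e$, taken up to sign, is called a \emph{graph system} on $M$. We put
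$$\sigma(Y):=\sum_{y\in Y}\R_{>0}\,y^2,\qquad \langle Y^2\rangle:=\sum_{y\in Y}\R\,y^2 .$$
The elements of the cones $\sigma(Y)$ are the \emph{graph forms} on $M$.
\end{df}

By contracting edges, we can arrange that $e\mapsto y_e$ is a bijection onto $Y$. We then call $G$ \emph{reduced}. If $M$ has rank $r\ge2$, every vertex of a reduced graph has valence at least three, so
\begin{equation}\label{count}
\#Y\le 3r-3 .
\end{equation}
Deleting edges shows that the non-zero restrictions of $Y$ to the common kernel of a subset of $Y$ form a graph system. Contracting a forest shows that a subset of $Y$ of rank $r$ is a graph system.

\begin{lem}\label{facts}
\begin{enumerate}
\item The squares of the elements of a graph system are linearly independent.
\item The cones $\sigma(Y)$ are pairwise disjoint, and locally finite in the space of positive definite forms. If $\sigma(Y)$ meets the closure of $\sigma(Y')$, then $Y\subset Y'$. In rank at least four, the graph forms are a closed nowhere dense subset of that space.
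\item Whether a reduced graph has a cut point depends only on its system. If $G$ is simple and $3$-connected, a graph without bridges that has the same system is a subdivision of $G$, and the two identifications of $M$ with the homology agree up to sign.
\end{enumerate}
\end{lem}

\begin{proof}
The $\sigma(Y)$ are simplicial cones of the second Voronoi decomposition (\cite{BMV}, \cite{MV}). With (\ref{count}), this gives the first two statements. The third follows from Whitney's theorem \cite{Wh} that graphs with the same cycles are $2$-isomorphic.
\end{proof}

If the Jacobian of a curve $D$ over $K$ has toric reduction, then $D$ is a Mumford curve. The lattice of $JD$ is then the homology of the dual graph of the stable reduction, and $Q_{JD}=\sum l_ey_e^2$, where $l_e>0$ is the thickness of the node $e$ (\cite{MD}, \cite{GvdP}). In particular, $Q_{JD}$ is a graph form.

\section{A Schottky relation}

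We start with the simplest kind of isogeny, the one that raises all periods to the same power. It is controlled by a degenerate Schottky relation, of the kind studied by Gerritzen \cite{Ge}. Write $(a,b;c,d)=\frac{(a-c)(b-d)}{(a-d)(b-c)}$.

\begin{lem}\label{cross}
Let $\alpha,\beta$ be cycles in the dual graph of a Mumford curve that meet in one vertex $P$ and nowhere else. Suppose $\alpha$ leaves $P$ through the node $a$ and returns through $b$, and $\beta$ leaves through $c$ and returns through $d$. Then the period $q(\alpha,\beta)$ is a unit, and its residue is the cross ratio $(a,b;c,d)$ on the component $P$.
\end{lem}

\begin{proof}
The two cycles lift to two members of a basis of the Schottky group $\Gamma$, with axes through a common lift of $P$. In terms of their fixed points, the formula of Manin and Drinfeld \cite{MD} reads
$$q(\alpha,\beta)=\prod_{\gamma\in\langle\alpha\rangle\backslash\Gamma/\langle\beta\rangle}(\alpha^+,\alpha^-;\gamma\beta^+,\gamma\beta^-).$$
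The factor of the trivial double coset reduces to $(a,b;c,d)$. For every other factor the two axes are disjoint, so it reduces to $1$.
\end{proof}

\begin{lem}\label{menger}
Consider four edges at a vertex $P$ of a simple $3$-connected graph $G$. At least two of the three ways of pairing them are realized by two cycles that meet only in $P$.
\end{lem}

\begin{proof}
The other end points are four distinct vertices of the $2$-connected graph $G-P$. Given any pairing, Menger's theorem provides two disjoint paths in $G-P$ from one pair to the other. These realize a different pairing.
\end{proof}

\begin{prop}\label{scalar}
Let $K$ have the same characteristic as its residue field. Let $X$ be a Mumford curve over $K$ with lattice $H$, whose dual graph is simple and $3$-connected. Suppose that some component of the reduction has four nodes with cross ratio transcendental over the prime field. Let $D$ be a Mumford curve with lattice $H\oplus M'$, and let $m\in\Q_{>0}$. Suppose that $Q_{JD}$ is the orthogonal sum of $mQ_{JX}$ and a graph form on $M'$, and that $q_{JD}=q_{JX}^m$ on $H$ up to roots of unity. Then $m$ is a power of $p$.
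\end{prop}

\begin{proof}
We have $(a,b;d,c)+(a,d;b,c)=1$. So Lemmas \ref{cross} and \ref{menger} give cycles $\alpha,\beta,\alpha',\beta'$ such that $q_{JX}(\alpha,\beta)$ and $q_{JX}(\alpha',\beta')$ have residues $\lambda$ and $1-\lambda$, with $\lambda$ transcendental.

The system of $D$ is the union of the systems of the two summands. The edges of its dual graph that belong to the first summand form a subgraph with homology $H$. By \ref{facts}(3), this is a subdivision of the graph of $X$. Hence $q_{JD}(\alpha,\beta)$ and $q_{JD}(\alpha',\beta')$ also have residues of the form $\mu$ and $1-\mu$. Up to roots of unity, $\mu=\lambda^m$ and $1-\mu=(1-\lambda)^m$.

Applying a power of Frobenius to $\mu$, we may assume that $m=r/s$ with $r,s$ positive integers not divisible by $p$. Write $\lambda=\tau^s$. Then
$$(1-\zeta\tau^r)^s=\zeta'(1-\tau^s)^r$$
for roots of unity $\zeta,\zeta'$. This is an identity of polynomials in $\tau$. The two sides have $r$ and $s$ distinct roots, so $r=s$.
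\end{proof}

\section{Segments of graph forms}

Next we ask when a line segment of graph forms can cross from one cone $\sigma(Y)$ into another. This does happen: $x_1^2+x_2^2+\epsilon x_1x_2$ is a graph form for small $\epsilon$ of either sign. We show that it always requires a way of cutting the graph along at most two vertices.

\begin{df}
Let $Y$ be a graph system on $M$, and $V=M\otimes\R$. A \emph{separation} of $Y$ is a pair of subspaces $V_1,V_2\subset V$ with $\dim V_1+\dim V_2\ge\dim V-1$, such that every $y\in Y$ vanishes on $V_1$ or on $V_2$.
\end{df}

\begin{prop}\label{segment}
Let $Q\in\sigma(Y)$, and let $R$ be a symmetric bilinear form such that $Q+\epsilon R$ is a graph form for all real $\epsilon$ close to zero. If $R(V_1,V_2)=0$ for every separation $(V_1,V_2)$ of $Y$, then $R\in\langle Y^2\rangle$.
\end{prop}

\begin{proof}
By \ref{facts}(2), there are graph systems $Y_+,Y_-\supset Y$ with $Q\pm\epsilon R\in\sigma(Y_\pm)$ for small $\epsilon>0$. Thus
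\begin{equation}\label{signs}
\pm R=\sum_{y\in Y_\pm}c_y^\pm\,y^2,\qquad c_y^\pm>0\ \text{ for } y\notin Y .
\end{equation}
By \ref{facts}(1), the assertion is equivalent to $Y_+=Y$, and also to $Y_-=Y$.

Let $G_\pm$ be a reduced graph for $Y_\pm$. The edges outside $Y$ form a forest, and we give them the lengths $c_y^\pm$. Contracting this forest in $G_+$, respectively $G_-$, gives reduced graphs $G$ and $G'$ for $Y$. Over each vertex $P$ of $G$ lies a metric tree $T_P\subset G_+$, to which the edges at $P$ are attached. If two cycles $\alpha,\beta$ of $G$ meet only in $P$, then by (\ref{signs})
\begin{equation}\label{overlap}
R(\alpha,\beta)=\text{the signed length of the overlap of their lifts in } T_P .
\end{equation}
The same holds for $-R$ and $G'$.

We use induction on the rank, which we may assume to be at least two. Observe that $Q\pm\epsilon R$ restrict to graph forms on the homology of any subgraph of $G$. There are four cases.

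\medskip
(1) \emph{$G$ has a cut point.} Then $V=V_1\oplus V_2$, where the $V_i\ne0$ are the homology spaces of two complementary subgraphs. A separation $(V',V'')$ of the system on $V_1$ gives the separation $(V',V''+V_2)$ of $Y$, and similarly for $V_2$. So the induction hypothesis applies to both restrictions of $R$. Since $R(V_1,V_2)=0$, we get $R\in\langle Y^2\rangle$.

\medskip
(2) \emph{$G$ has no cut point and has two vertices.} Then $V$ is the space of vectors with coordinate sum zero in $\R^Y$. Extend $R$ to a symmetric matrix $(r_{ab})$. Every partition of $Y$ in two parts gives a separation, so $r_{ac}+r_{bd}=r_{ad}+r_{bc}$ for distinct $a,b,c,d$. Hence $r_{ab}=s_a+s_b$ for $a\ne b$ and suitable numbers $s_a$. The matrix $(s_a+s_b)$ vanishes on $V$, so $R$ is represented by a diagonal matrix, as required.

\medskip
(3) \emph{$G$ is simple and $3$-connected.} By \ref{facts}(3) we can identify $G'$ with $G$. Take four edges $a,b,c,d$ at a vertex $P$. Let $\delta_\pm$ be the distance between their points of attachment in the tree of $G_\pm$ over $P$, and put
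$$s_1^\pm=\delta_\pm(a,b)+\delta_\pm(c,d),\quad s_2^\pm=\delta_\pm(a,c)+\delta_\pm(b,d),\quad s_3^\pm=\delta_\pm(a,d)+\delta_\pm(b,c).$$
The signed overlap of the paths from $a$ to $b$ and from $c$ to $d$ is $(s_3^\pm-s_2^\pm)/2$. By Lemma \ref{menger} and (\ref{overlap}), the overlaps in the two trees are opposite for at least two of the three pairings. So $s_i^++s_i^-$ is independent of $i$.

In a tree, the largest of the three sums is attained at least twice. Therefore both the largest and the smallest of the $s_i^+$ are attained twice, and they are all equal. This says that no edge of $T_P$ separates two of $a,b,c,d$ from the other two. All valences in $G_+$ are at least three, so $T_P$ has no edges. Hence $Y_+=Y$.

\medskip
(4) \emph{None of the above.} Choose two vertices $P,P'$ that either disconnect $G$ or are joined by parallel edges. Let $G_1$ consist of one component of the graph $G-\{P,P'\}$, together with the edges joining it to $P$ and $P'$. Let $G_2$ consist of the remaining edges. Both subgraphs are connected and contain $P$ and $P'$. Their homology spaces $V_1,V_2$ are non-zero, since all valences are at least three. Let $z$ be a cycle made up of a path from $P$ to $P'$ in each $G_i$. Then $V=V_1\oplus V_2\oplus\R z$, and $(V_1,V_2)$ is a separation. Let $y_0$ be the linear form that vanishes on $V_1+V_2$ and has $y_0(z)=1$. We claim:
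\begin{equation}\label{claim}
\text{if $y\in Y_+\cup Y_-$ vanishes on $V_1$ or on $V_2$, then $y\in Y\cup\{y_0\}$.}
\end{equation}

Say $y$ vanishes on $V_1$. The space $V_2+\R z$ is the homology of a subgraph, whose system consists of the restrictions of $y_0$ and of the edges of $G_2$. If $(V',V'')$ is a separation of that system, then $y_0$ vanishes on one member, say $V'\subset V_2$. Then $(V',V''+V_1)$ is a separation of $Y$. So the induction hypothesis applies to $V_2+\R z$. It shows that on this space $y$ agrees, up to sign, with $0$, with $y_0$, or with an edge of $G_2$. All of these vanish on $V_1$, which proves (\ref{claim}).

Now let $y\in Y_+\setminus Y$, and suppose it vanishes on neither $V_1$ nor $V_2$. Its edge then lies in $T_P$ or $T_{P'}$, say in $T_P$. It separates two edges $a,b$ of $G_1$ at $P$, and also two edges $c,d$ of $G_2$ at $P$. By the choice of $G_1$, there is a cycle $\alpha$ in $G_1$ through $a,b$ that avoids $P'$. As $P$ is not a cut point, there is a cycle $\beta$ in $G_2$ through $c,d$. By (\ref{overlap}), $R(\alpha,\beta)\ne0$, contrary to the hypothesis. So (\ref{claim}) gives $Y_+\subset Y\cup\{y_0\}$.

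Suppose $Y_+\neq Y$. By \ref{facts}(3), $G'$ also falls under case (4). By symmetry, $Y_-\setminus Y$ therefore consists of a single form $y$. Since $R(V_1,V_2)=0$, formula (\ref{signs}) shows that $y$ vanishes on $V_1$ or on $V_2$. Hence $y=y_0$ by (\ref{claim}). But then (\ref{signs}) says that the coefficient of $y_0^2$ in $R$ is both positive and negative.
\end{proof}

\section{The M\"obius ladder}

From now on $g\ge4$, and $G$ is the M\"obius ladder of genus $g$. Its vertices are the elements $i\in\Z/(2g-2)$. Its edges are the \emph{rim} edges $\{i,i+1\}$ and the \emph{rungs} $\{i,i+g-1\}$. For $g=4$, this is $K_{3,3}$. We use the following notation:
\begin{itemize}
\item $E$ is the set of edges, and $H=H_1(G,\Z)$;
\item $x_e$ is the coefficient of $e\in E$, for some choice of orientation;
\item $Q_l=\sum_el_ex_e^2$ for $l\in\R^E$;
\item $W$ is a rational vector space of dimension $n$, with a positive definite form $S$.
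\end{itemize}

\begin{lem}\label{ladder}
A cut of $G$ with at most three edges has a single vertex on one side. If $e_0$ is a rung, then $G/e_0$ is simple and $3$-connected.
\end{lem}

\begin{proof}
Such a cut contains exactly two rim edges. So one side is an arc with $s\le g-1$ vertices, and the cut has $s+2$ edges. In particular, the trivalent graph $G$ is $3$-connected. The graph $G/e_0$ is simple because $G$ has no triangles. It is $3$-connected because removing the two ends of $e_0$ from $G$ leaves a ladder, which is $2$-connected.
\end{proof}

The next lemma will verify the hypothesis of Proposition \ref{segment}. It is here that $g\ge4$ is essential.

\begin{lem}\label{hyperplane}
Let $\Theta\subset\R^E$ be a linear hyperplane that meets $\R_{>0}^E$. Let $V_1,V_2\subset H\otimes W\otimes\C$ be subspaces with $\dim V_1+\dim V_2\ge gn-1$. If they are orthogonal for the bilinear forms $Q_l\otimes S$ with $l\in\Theta$, then they are orthogonal for all $Q_l\otimes S$.
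\end{lem}

\begin{proof}
In this proof, $H$ and $W$ denote the complexified spaces. Let $\sum\nu_el_e=0$ be an equation of $\Theta$. We first show:
\begin{equation}\label{one}
\text{if $H_1,H_2\subset H$ are non-zero and orthogonal for all $l\in\Theta$, then $\dim H_1+\dim H_2\le g-2$.}
\end{equation}
Otherwise the sum is at least $g-1\ge3$, so we may assume $\dim H_1\ge2$. For $\alpha\in H_1$ and $\beta\in H_2$, the vector $(x_e(\alpha)x_e(\beta))_e$ is a multiple of $\nu$. Choose $e$ with $\nu_e\ne0$, and put $H_1'=H_1\cap\ker x_e\neq0$. Then the supports of $H_1'$ and $H_2$ have no edge in common. As $G$ is trivalent, they have no vertex in common either.

Contract every component of the two supports to a point. The resulting graph has first Betti number at most $g-\dim H_1'-\dim H_2\le2$. On the other hand, by Lemma \ref{ladder}, two of these points cannot be separated by three edges. By Menger's theorem they are joined by four edge-disjoint paths, so the Betti number is at least three. This proves (\ref{one}).

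Now take a full flag $0=W_0\subset\dots\subset W_n=W$. Let $H_1^i\subset H$ be the image of $V_1\cap(H\otimes W_i)$ in $H\otimes W_i/W_{i-1}$. Let $H_2^i\subset H$ be the image of $V_2\cap(H\otimes W_{i-1}^\perp)$ in $H\otimes W_{i-1}^\perp/W_i^\perp$. The spaces $H_1^i$ and $H_2^i$ are orthogonal for $l\in\Theta$, and the $2n$ dimensions add up to at least $gn-1$. By (\ref{one}), each of these $2n$ spaces is $0$ or $H$, with at most one exception, which is a hyperplane. So one of $V_1,V_2$ has dimension divisible by $g$, say $V_1$. It follows that all $H_1^i$ are $0$ or $H$, for \emph{every} flag.

Let $W'\subset W$ be maximal with $H\otimes W'\subset V_1$. Suppose that the inclusion is strict, and let $W''\supset W'$ be minimal such that
$$V':=\bigl(V_1\cap(H\otimes W'')\bigr)/(H\otimes W')\ne0 .$$
A non-zero linear form on $W''/W'$ induces a map $V'\to H$. This map is injective by minimality, and surjective by the previous paragraph. So its determinant is a homogeneous polynomial of positive degree on the dual of $W''/W'$ that vanishes only at zero. Hence $\dim W''/W'=1$ and $H\otimes W''\subset V_1$, a contradiction.

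Thus $V_1=H\otimes W'$. Since $Q_l$ is positive definite for some $l\in\Theta$, we get $V_2\subset H\otimes W'^\perp$, and the lemma follows.
\end{proof}

\begin{prop}\label{split}
Let $M\subset H\otimes W$ be a lattice on which $Q_l\otimes S$ is a graph form for every $l\in\R_{>0}^E$. Then $M=\bigoplus_{i}H\otimes w_i$ for an orthogonal basis $w_1,\dots,w_n$ of $W$.
\end{prop}

\begin{proof}
The preimages of the cones $\sigma(Y)$ form a locally finite partition of $\R_{>0}^E$ into relatively open convex pieces. Suppose the piece of some $Y$ has codimension one, and spans the hyperplane $\Theta$. Every separation of $Y$ is orthogonal for $Q_l\otimes S$ when $l\in\Theta$, hence for all $l$ by Lemma \ref{hyperplane}. By Proposition \ref{segment}, all $Q_l\otimes S$ lie in $\langle Y^2\rangle$. So the piece is open, a contradiction.

The pieces of higher codimension do not disconnect $\R^E_{>0}$. Hence there is only one open piece. Being convex and dense, it is all of $\R_{>0}^E$. Let $Y$ be its system.

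Each $x_e^2\otimes S$ is now a non-negative combination of the $y^2$ with $y\in Y$, and each $y$ occurs for some $e$. A form that occurs for $e$ vanishes on $\ker(x_e)\otimes W$, so it equals $x_e\otimes s$ with $s\in W^*$. No two $x_e$ are proportional. Therefore
$$Y=\{x_e\otimes s\mid e\in E,\ s\in\Sigma_e\},\qquad S\in\sum_{s\in\Sigma_e}\R_{>0}\,s^2\quad\text{for each }e,$$
where $\Sigma_e$ is a finite spanning subset of $W^*$, taken up to sign.

Let $z$ be a cycle of $G$. The common kernel of the $x_e\otimes s$ with $e$ not on $z$ is $z\otimes W$. So the union of the $\Sigma_e$ for $e$ on $z$ is a graph system. By \ref{facts}(1), $S$ has only one expression in its squares, so these $\Sigma_e$ coincide. Any two edges lie on a cycle, so all $\Sigma_e$ are equal to one set $\Sigma$. Since $Y$ generates the dual of $M$, we get $M=H\otimes N$, where $N\subset W$ is a lattice with graph system $\Sigma$.

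It remains to see that $\Sigma$ is linearly independent, for then its dual basis is as required. If it is not, a graph for $\Sigma$ contains two vertices joined by three internally disjoint paths. The homology $N'\subset N$ of this subgraph has rank two, and $\Sigma$ restricts to three forms on it. Then $Y$ restricts to a graph system on $H\otimes N'$, of rank $2g$ and with $9g-9>6g-3$ elements. This contradicts (\ref{count}).
\end{proof}

\section{The generic curve}

We now return to curves. Let $k_0$ be the algebraic closure of the prime field, and $F_0=k_0(M_g)$. Let $X$ be the generic curve over $F_0$, and $A=JX$. For $\ell\ne p$, the absolute Galois group of $F_0$ acts on $T_\ell A$ through the full group $\Sp(T_\ell A)$ (\cite{DM}, \S5). In particular, $A$ has geometric endomorphism ring $\Z$.

\begin{se}[A family of valuations]\label{vals}
Let $X_0$ be the stable curve over $k_0$ with rational components and dual graph $G$. Its universal deformation is defined over $O=k_0[[t_e:e\in E]]$, where $t_e$ smooths the node $e$. This embeds $F_0$ into the fraction field $F$ of $O$. For $l\in\R_{\ge0}^E$, let $v_l$ be the monomial valuation on $F$ with $v_l(t_e)=l_e$. We use two kinds of $l$:
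\begin{itemize}
\item[(a)] All $l_e$ are positive. The dual graph of $X$ at $v_l$ is $G$.
\item[(b)] $l_{e_0}=0$ for one rung $e_0$, and the other $l_e$ are positive. The dual graph is $G/e_0$. The four nodes on the new component have a cross ratio that degenerates at $t_{e_0}=0$, so it is transcendental over $k_0$.
\end{itemize}
In both cases $X$ is a Mumford curve, with lattice $H$ and form $Q_l$.

The maps $\pi_\ell\colon T_\ell A\to H\otimes\Z_\ell$ depend neither on $l$, nor on the extension of $v_l$ to a larger field. Indeed, the relative $\mathrm{Pic}^0$ over $O$ is semi-abelian, and the finite part of its $r$-torsion is $\Hom(H,\mu_r)$. Over the closure of the center of $v_l$, it is a torus with character group $H$. So this one subgroup scheme of $A[r]$ is the $r$-torsion of the uniformizing torus for every $v_l$. The map $A[r]\to H/rH$ is the Cartier dual of its inclusion.
\end{se}

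\begin{thm}\label{generic}
Let $X$ be a very general curve of genus $g\ge4$ over an algebraically closed field $k$ of any characteristic. Let $D$ be a curve over $k$ whose Jacobian is isogenous to $(JX)^n$, with $n\ge1$. Then $n=1$, and $D$ is a Frobenius twist of $X$.
\end{thm}

\begin{proof}
The curve $X$ is the base change of the generic curve along an embedding $F_0\to k$. After enlarging $k$, we may assume that it extends to $F$. Put $B=JD$, and let $\varphi$, $W$, $S$, $L_\ell$ be as in \ref{unif}. These do not involve a valuation.

For each $l$ as in \ref{vals}, extend $v_l$ to a real valuation of $k$ and complete. By (\ref{transfer}) and \ref{vals}, the lattice $M\subset H\otimes W$ of $B$ is the same for all $l$, and $Q_l\otimes S$ is a graph form on it. Using the valuations (a), Proposition \ref{split} gives
$$M=H\otimes N,\qquad N=\Z w_1\oplus\dots\oplus\Z w_n,$$
with orthogonal $w_i$. Put $m_i=S(w_i,w_i)$. At a valuation of kind (b), Lemma \ref{ladder} and (\ref{transfer}) allow us to apply Proposition \ref{scalar} to each summand. So every $m_i$ is a power of $p$.

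We claim that $L_\ell=T_\ell A\otimes N$ for all $\ell$. For $\ell=p$ this holds because $\pi_p$ is bijective. For $\ell\ne p$, choose a symplectic basis $f_1,\dots,f_{2g}$ of the dual of $T_\ell A$ such that $\pi_\ell=(f_1,\dots,f_g)$. Any $\gamma\in\Sp(T_\ell A)$ is induced by an element of $\Aut(k/F_0)$, and the corresponding conjugate of $D$ has lattice $\gamma L_\ell$. Proposition \ref{split} applies to this curve too, so
$$(f_1\otimes1)(\gamma L_\ell)=(f_2\otimes1)(\gamma L_\ell).$$
Any two distinct orthogonal members of the basis are of the form $f_1\gamma,f_2\gamma$. Hence all the $(f_i\otimes1)(L_\ell)$ are equal, and they equal $N\otimes\Z_\ell$. Therefore $L_\ell\subset T_\ell A\otimes N$. Both lattices are self-dual, the second because the $m_i$ are $\ell$-adic units. The claim follows.

The Frobenius quasi-isogeny $A\to A^{(m_i)}$ is bijective on all Tate modules, and pulls the principal polarization back to $m_i$ times that of $A$. So the basis $w_1,\dots,w_n$ defines a quasi-isogeny
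$$B\to A^{(m_1)}\times\dots\times A^{(m_n)}$$
that respects the principal polarizations and is bijective on all $T_\ell$. In particular, it is an isomorphism on the \'etale parts of the $p$-divisible groups, and by duality on their multiplicative parts. The varieties are ordinary, so it is an isomorphism. The polarized Jacobian of a curve is indecomposable, so $n=1$. By Torelli's theorem, $D\cong X^{(m_1)}$.
\end{proof}

\begin{cor}
For $X$ as in the theorem, suppose that $(JX)^n$ is isogenous to $JD_1\times\dots\times JD_r$, where the $D_i$ have positive genus. Then $r=n$, and every $D_i$ is a Frobenius twist of $X$.
\end{cor}

\begin{proof}
Since $JX$ is simple, each $JD_i$ is isogenous to a power of it.
\end{proof}

\section{Curves over global fields}

A curve over a global field has only finitely many places of bad reduction, so the cone of valuations in \ref{vals} is no longer available. We replace it by one valuation and the Galois conjugates of $D$. This bounds the isogeny, and Theorem \ref{generic} then deals with the finitely many degrees that remain.

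\begin{df}
Let $Q$ be a positive definite form on a lattice $H$ of rank $g$. A curve $X$ of genus $g$ over a field $K$ is \emph{$Q$-admissible} if
\begin{itemize}
\item for some real valuation of $K$, it is a Mumford curve whose lattice and form are similar to $(H,Q)$;
\item the image of the absolute Galois group of $K$ in $\prod_\ell\Aut(T_\ell JX)$ contains
$$\Pi:=\SL(T_pJX)\times\prod_{\ell\ne p}\Sp(T_\ell JX).$$
\end{itemize}
\end{df}

\begin{prop}\label{bounded}
There is a constant $d(Q)$ with the following property. Let $X$ be $Q$-admissible over $K$, and let $D$ be a curve over an algebraically closed field $k\supset K$, with $JD$ isogenous to $JX$. Then for some Frobenius twist $D'$ of $D$ there is an isogeny $JD'\to JX$ of degree at most $d(Q)$ that respects the polarizations up to a multiple.
\end{prop}

\begin{proof}
Put $A=JX$. The Galois image forces $\End(A_k)=\Z$. Extend the valuation to $k$ and use the notation of \ref{unif}, with $n=1$. Scale $\varphi$ so that $L_\ell\subset T_\ell A$ and $L_\ell\not\subset\ell\, T_\ell A$ for all $\ell$. Let $r$ be the exponent of the finite group $\prod T_\ell A/L_\ell$.

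For $\ell\ne p$, the lattice $L_\ell$ is self-dual up to a scalar. So in some symplectic basis of $T_\ell A$ it is diagonal, with entries $\ell^{a_1},\dots,\ell^{a_g},\ell^{b_1},\dots,\ell^{b_g}$, where
$$0=a_1\le\dots\le a_g\le b_g\le\dots\le b_1,\qquad a_i+b_i=b_1 .$$
Some translate of $L_\ell$ under $\Sp(T_\ell A)$ is therefore mapped by $\pi_\ell$ to a lattice with elementary divisors $1,\ell^{b_2},\dots,\ell^{b_g}$. Note that $b_2\ge b_1/2$. After replacing $D$ by a conjugate over $K$, we can thus assume that $H/M$ has exponent at least $\sqrt r$, and that $M$ is not contained in any $\ell H$.

Every $\gamma\in\SL(H)$ is induced by an element of $\Pi$. So $Q$ is a graph form on every $\gamma M$. By equidistribution of Hecke points \cite{COU}, the similarity classes of the $(\gamma M,Q)$ become equidistributed in the space of all similarity classes of lattices of rank $g$, as the index of such an $M$ tends to infinity. In view of \ref{facts}(2), this bounds $r$ in terms of $Q$.

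Twisting $D$ by Frobenius multiplies the number $S$ by a power of $p$ and does not change the $L_\ell$. So we can make $S$ a $p$-adic unit. Then, by duality on the $p$-divisible groups, both $r\varphi$ and $r\varphi^{-1}$ are isogenies. Hence $r\varphi$ has degree at most $r^{4g}$.
\end{proof}

\begin{prop}\label{exist}
Let $k$ be algebraically closed and not algebraic over a finite field. For a suitable $Q$, the $Q$-admissible curves over subfields of $k$ are Zariski dense in $M_g(k)$.
\end{prop}

\begin{proof}
We distinguish two cases.

\medskip
(1) \emph{Characteristic zero.} Over some number field $K_0$, choose a dense open set $U'\subset M_g$ of curves without automorphisms, with a finite \'etale map onto an open set $U\subset\P^{3g-3}$. We may assume that some $x_0\in U'(K_0)$ is a Mumford curve at a place $v$. Let $Q$ be its form. The curves $v$-adically close to $x_0$ have the same form. So for a set of $u\in U(K_0)$ of positive density, some point $x$ above $u$ satisfies the first condition of admissibility.

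For an abelian scheme over $U$, Zywina proves that the adelic Galois image of the fiber at $u$ has index at most a constant $c$ in the image of $\pi_1(U)$, for a set of $u$ of density one (\cite{Zy}, Theorem 1.1). By Hilbert's irreducibility theorem, we can also require that the two images agree at the set of primes $\ell\le c$ (\cite{Zy}, \S2.1). Apply this to the Weil restriction of the Jacobian from $U'$ to $U$.

The geometric monodromy group of $U'$ is $\Sp_{2g}(\hat\Z)$. So the Galois image at $x$ meets $\Sp_{2g}(\hat\Z)$ in a subgroup of index at most $c$. This subgroup contains $\Sp_{2g}(\Z_\ell)$ for $\ell>c$, because that group is generated by pro-$\ell$ subgroups. It maps onto $\prod_{\ell\le c}\Sp_{2g}(\Z_\ell)$, because that group is perfect. Hence it is all of $\Sp_{2g}(\hat\Z)$, and $x$ is $Q$-admissible. A set of positive density is Zariski dense.

\medskip
(2) \emph{Characteristic $p$.} Blow up the point $X_0$ of the stack $\overline{\mathcal M}_g$ over $\overline{\F}_p$. At a general point of the exceptional divisor all $t_e$ vanish to order one, so we take $Q=\sum x_e^2$. Let $\mathcal V$ be the bundle of tricanonical forms, and let $Z$ be the coarse space of the projective bundle $\P(\mathcal V\oplus\mathcal V)$ over the blow-up. It is a normal projective variety. A non-trivial automorphism of a stable curve acts on the fiber of $\mathcal V$ by a non-scalar matrix. So outside a subset of codimension at least two, $Z$ is smooth and carries a stable curve. Let $Z^\circ$ be the part of this locus where the curve is smooth.

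The Jacobian over $Z^\circ$ has the same monodromy as over $M_g$. This is $\prod_{\ell\ne p}\Sp_{2g}(\Z_\ell)$ away from $p$ \cite{DM}, and $\GL_g(\Z_p)$ at $p$, over the ordinary locus (\cite{Ek}, \cite{AP}). Let $C\subset Z$ be a general linear section of dimension one. It avoids the singular loci of $Z$ and of the boundary, and meets every boundary divisor transversally.

The connected coverings of $Z^\circ$ given by torsion of order prime to $p$ are tame along the boundary divisors, because the reduction there is semi-abelian. They all remain connected over $C$, by the tame Lefschetz theorem (\cite{Dr}, Appendix C; cf.\ \cite{EK}): in the normalization of $Z$ in such a covering, the preimage of $C$ is connected, and it is smooth by Abhyankar's lemma. By Bertini's theorem, the covering given by the finite Frattini quotient of $\GL_g(\Z_p)$ also remains irreducible over a general $C$.

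So the Galois image of $K=\overline{\F}_p(C)$ maps onto both monodromy groups. These have no common non-trivial quotient, so the image is their product. Hence the curve over $K$ is $Q$-admissible. Finally, $K$ has infinitely many $\overline{\F}_p$-embeddings into $k$, and the union of the curves $C$ is dense in $Z$.
\end{proof}

\begin{thm}\label{global}
Let $g\ge4$, and let $k$ be an algebraically closed field that is not algebraic over a finite field, for example $\overline{\Q}$ or $\overline{\F_p(t)}$. There is a Zariski dense set of curves $X\in M_g(k)$ such that every curve whose Jacobian is isogenous to $JX$ is a Frobenius twist of $X$.
\end{thm}

\begin{proof}
Take $Q$ as in Proposition \ref{exist}. Consider the pairs $(X,D)$ that admit an isogeny $JD\to JX$ of degree at most $d(Q)$ respecting the polarizations up to a multiple. They form a constructible subset of $M_g\times M_g$ over the prime field. By Theorem \ref{generic}, its geometric generic fiber over the first factor consists of Frobenius twists. This holds also over an uncountable field, so that fiber is finite. Hence there is a dense open set $U\subset M_g$ such that $D$ is a Frobenius twist of $X$ for every such pair with $X\in U$. By Proposition \ref{bounded}, every $Q$-admissible curve in $U$ has the required property. These curves are Zariski dense by Proposition \ref{exist}.
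\end{proof}

\begin{rem}
Theorem \ref{global} concerns the first power only. We do not know whether a curve over $\overline{\Q}$ or $\overline{\F_p(t)}$ can satisfy the conclusion of Theorem \ref{generic} for all $n$ at once. The method also says nothing about curves over $\overline{\F}_p$. Nor does it cover hyperelliptic curves, whose graphs do not have the connectivity used in Lemma \ref{hyperplane}.
\end{rem}

\end{document}
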